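\documentclass[12pt]{article}
\usepackage[a4paper,total={6.5in,9.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HD}{\mathbf{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Mean}{\mathsf{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\slim}{\operatorname*{s-lim}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{definition}[theo]{Definition}
\allowdisplaybreaks

\title{Asymptotic Completeness for the Pseudo-Relativistic Non-Autonomous
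Schr\"odinger Equation with Coulomb Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove asymptotic completeness for an atom with any number of pseudo-relativistic
electrons and Coulomb interactions, driven by a smooth, spatially decaying potential of
arbitrary size which may depend on time forever. Every solution splits into ions of size
$o(t)$ and free electrons moving strictly slower than light. If the potential is periodic
in time, the ions are Floquet bound states and there is no singular continuous spectrum.
Energy conservation is replaced by the monotonicity of a weighted null energy and by a
bound $C_\varepsilon t^\varepsilon$, in operator norm, on the work done by the potential.
\end{abstract}

\section{Introduction}

We study $N\ge1$ pseudo-relativistic electrons in $\R^3$. They repel each other, are
attracted by a point nucleus at the origin, and are driven by an external potential $V_t$.
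With the Planck constant, the speed of light and the mass set to $1$, the equation on
$L^2(\R^{3N})$ is
\begin{equation}\label{eq:main}
 i\partial_t\psi_t=H(t)\psi_t,\qquad H(t)=H_0+\sum_{j=1}^NV_t(x_j),
\end{equation}
where
\[
 H_0=\sum_{j=1}^N\Big(\sqrt{1-\Delta_j}-\frac{z}{|x_j|}\Big)+\sum_{i<j}\frac{\alpha}{|x_i-x_j|}.
\]
Throughout, $\alpha>0$, $0\le z<2/\pi$, and $V$ is a smooth real function on
$\R\times\R^3$ such that
\begin{equation}\label{eq:V}
 \forall k,\beta,\qquad |\partial_t^k\partial_x^\beta V_t(x)|\le C_{k,\beta}\langle x\rangle^{-1-|\beta|}.
\end{equation}
Then $H_0$ is self-adjoint with form domain $H^{1/2}$ \cite{Herbst}, and \eqref{eq:main}
has a unitary propagator $U(t,t_0)$. We write $U_t=U(t,0)$. Condition \eqref{eq:V} allows
an endless train of localized pulses, as well as smeared nuclei vibrating in a bounded
region. It requires neither smallness nor decay in time.

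For one particle, Breteaux, Faupin and Grasselli \cite{BFG}, refining a method of Sigal and
Wu \cite{SigalWu}, showed that solutions are exponentially small outside of the light cone,
whatever $V_t$ may be. A many-body version is in \cite{BDFGL}. Our purpose is to determine
what happens inside the cone.

Propagation estimates were developed to answer this question. For non-relativistic
particles and static potentials they led to the proofs of asymptotic completeness by Sigal
and Soffer, Graf, and Derezi\'nski \cite{SS87,Graf,Der93,SS94}, see also \cite{DG}. These
proofs use the conservation of energy and the quadratic form of the kinetic energy, and
\eqref{eq:main} has neither. For time-periodic Schr\"odinger operators, completeness is known
for two bodies \cite{Yajima,KY}, and for three bodies under strong conditions which include
exponential decay of the potentials \cite{Nakamura}. The spectral theory for $N$ bodies is
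developed in \cite{MS}. Skibsted \cite{Skibsted} recently showed that the scattering states
are exactly the continuum states of finite asymptotic energy. Completeness thus amounts to
excluding an unlimited absorption of energy, which is left open there for $N\ge3$.
For non-quadratic kinetic energies there are Mourre estimates \cite{Der90,Gerard,Damak} and
Zieli\'nski's completeness theorems for dispersive charge transfer models
\cite{Zie1,Zie2,Zie3}, in which the time dependence comes from the prescribed motion of the
centres. The obstacles met by Graf's method in this setting are described in \cite{DyG}.
We know of no published completeness theorem for arbitrarily many particles with Coulomb
interactions under periodic or general driving, for either kinetic energy.

We now state the result. For $B\subset\{1,\dots,N\}$, let $F$ be its complement and let
$H_{0,B}$, $H_B(t)$, $U_{B,t}$ be the above operators for the electrons of $B$ alone. The
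states in which these electrons stay with the nucleus form the closed subspace
\[
 \cH_B:=\big\{\psi\in L^2(\R^{3|B|})\mid \forall\epsilon>0,\
 \|\one_{|x|\ge\epsilon t}U_{B,t}\psi\|\to0\text{ as }t\to\infty\big\},
 \qquad\cH_\emptyset:=\mathbb C .
\]
Such weakly bound states also occur in nonlinear scattering \cite{Tao}. With
$p_j=-i\nabla_j$ and $v_j=p_j/\langle p_j\rangle$, the Dollard phase \cite{Dollard} of the
other electrons is
\[
 S_B(t):=\sum_{j\in F}\Big(t\langle p_j\rangle+\frac{\alpha|B|-z}{|v_j|}\log t
 +\int_1^tV_r(rv_j)\,\dd r\Big)+\sum_{\substack{i,j\in F\\ i<j}}\frac{\alpha\log t}{|v_i-v_j|}.
\]

\begin{theo}\label{th:main}
For every $B$, the wave operator
\[
 \Omega_B:=\slim_{t\to\infty}U_t^*\big(U_{B,t}\otimes e^{-iS_B(t)}\big)
\]
exists on $\cH_B\otimes L^2(\R^{3|F|})$. The ranges are mutually orthogonal and
\[
 \bigoplus_B\operatorname{Ran}\Omega_B=L^2(\R^{3N}).
\]
Moreover $U_t^*f(x/t)U_t\to\sum_B\Omega_Bf(0,v_F)\Omega_B^*$ strongly, for every bounded
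continuous $f$.
\end{theo}

In particular no probability accumulates at the light cone: for every $\psi$ and $j$,
\[
 \lim_{c\uparrow1}\limsup_{t\to\infty}\|\one_{|x_j|\ge ct}U_t\psi\|=0.
\]
For periodic driving, the spaces $\cH_B$ can be identified.

\begin{cor}\label{cor:periodic}
Suppose that $V_{t+t_*}=V_t$ for some $t_*>0$. Then $\cH_B$ is the closed span of the
eigenvectors of $U_{B,t_*}$. The operator $U_{t_*}$ has no singular continuous spectrum, and
its absolutely continuous subspace is $\bigoplus_{|B|<N}\operatorname{Ran}\Omega_B$.
For every $\psi$ in $L^2$,
\[
 \lim_{\Lambda\to\infty}\sup_{t\ge0}\|\one_{|p|\ge\Lambda}U_t\psi\|=0.
\]
\end{cor}

\begin{rem}
Permutations of the electrons permute the $\Omega_B$, so both statements pass to particles
with spin and Fermi or Bose statistics. We do not treat homogeneous electric fields, several
point nuclei, or attractive pair forces.
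\end{rem}

The scenario to exclude is the following. An electron is ejected at high energy and collides
with electrons emitted earlier. One of them is sent back to the nucleus, is ejected at a
still higher energy, and so on. To rule this out we use the \emph{null energy}
\[
 n(x,p):=\langle p\rangle-\frac{x}{|x|}\cdot p .
\]
It is positive, its sum is conserved in a collision, and it is at most $1$ for a radially
outgoing electron, however large the energy. We find bounded weights $a,c$ for which
\begin{equation}\label{eq:idea}
 \sum_j\Big(a\big(|x_j|/t\big)\,n(x_j,p_j)-c\big(|x_j|/t\big)\Big)
\end{equation}
decreases along free trajectories and is bounded from below. The multiplier is akin to those
of the $r^p$ method of Dafermos and Rodnianski for the wave equation \cite{DR}. The lower
bound comes from the finite speed of light, so the argument does not apply to $-\Delta$.

The Coulomb force acts instantaneously, and a tight pair of very fast electrons can spoil the
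monotonicity of \eqref{eq:idea}. The next estimate ensures that such pairs have time to
separate. It is a many-body counterpart of Bourgain's bound on the growth of Sobolev norms
\cite{Bourgain}, with a different proof.

\begin{prop}\label{prop:energy}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $t,t_0$ in $\R$,
\[
 \|U(t,t_0)^*H_0U(t,t_0)-H_0\|_{\cB(L^2)}\le C_\varepsilon\langle t-t_0\rangle^\varepsilon .
\]
\end{prop}

The rest of the argument adapts known ideas: the monotonicity due to repulsion \cite{Lavine},
the comparison of localized dynamics \cite{DS}, Graf's first-order correction of a cutoff
\cite{Graf}, and Derezi\'nski's strategy of confining the slow particles to a region
$|x|\le t^{1-\kappa}$ \cite{Der93}. We carry them out without energy cutoffs.

\paragraph{Organisation of the Paper.}
Section \ref{sec:not} fixes the notations and the commutator calculus. Section
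\ref{sec:prop} contains the propagation estimates, and Section \ref{sec:wave} the proofs of
Theorem \ref{th:main} and Corollary \ref{cor:periodic}. Proposition \ref{prop:energy} is
proven in Section \ref{sec:energy}, independently of Sections \ref{sec:prop} and
\ref{sec:wave}.

\section{Notations and Definitions}\label{sec:not}

We set $\omega_j=\langle p_j\rangle$, $T=\sum_j\omega_j$, $W_{ij}=\alpha/|x_i-x_j|$,
$\hat x_j=x_j/|x_j|$, $u_j=x_j/t$ and $s_j=|u_j|$. A set of indices as a subscript restricts
to these electrons. An isolated cluster $\Gamma$ has the Hamiltonian
$H^\circ_\Gamma=T_\Gamma+\sum_{i<j\in\Gamma}W_{ij}$. The norm of $H^r$ is $\|\cdot\|_r$, and
$\re A=\frac12(A+A^*)$. We fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to
$0$ on $[2,\infty)$, and put $\theta=1-\chi$. The upper logarithmic mean is
\[
 \Mean(f):=\limsup_{\tau\to\infty}\frac1{\log\tau}\int_1^\tau f(t)\frac{\dd t}t .
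\]

\begin{definition}
A \emph{comparison Hamiltonian} is a family, for $t\ge1$,
\[
 K(t)=K_0+\sum_{j\in B}V_t(x_j)+I(t,x),\qquad K_0=H_{0,B}+\sum_\Gamma H_\Gamma^\circ ,
\]
where the clusters $\Gamma$ partition the complement of $B$, and $I$ is real and smooth, with
$|\partial_x^\beta I|\le C_\beta t^{-1-|\beta|}$ and $\nabla_{x_B}I=0$ for $|x_B|\ge Ct$.
A pair $(i,j)$ is \emph{coupled} if $W_{ij}$ occurs in $K_0$. The propagator is
$U_K(t,t_0)$, and $U_K(t)=U_K(t,1)$. Two solutions, of possibly different equations, are
\emph{asymptotic} if $\|\psi_t-\psi'_t\|\to0$.
\end{definition}

The family $H(t)$ is itself a comparison Hamiltonian. Kato's inequality
$|x|^{-1}\le\frac\pi2|p|$ gives $cT\le K_0\le CT$, so the scale of spaces of $K_0$ is $H^r$
for $|r|\le\frac12$. This persists slightly beyond $\frac12$, by the argument of
\cite{Sneiberg}. Indeed, by Hardy's inequality and interpolation,
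$\zeta\mapsto T^\zeta K_0T^{-\zeta}$ is analytic in $\cB(H^{1/2},H^{-1/2})$ for
$|\re\zeta|<\frac12$. It is invertible at $0$, hence near $0$. We can therefore fix
$\sigma\in(\frac12,1)$ with $\cD(K_0^\sigma)=H^\sigma$ for all the $K_0$. A solution is
\emph{regular} if it takes values in $H^\sigma\cap\cD(|x|)$. This dense space is preserved by
the dynamics, since $[T,x]$ is bounded.

Proposition \ref{prop:energy} implies
\begin{equation}\label{eq:growth}
 \|U_K(t,t_0)\|_{\cB(H^\sigma)}\le C_\varepsilon t^\varepsilon,\qquad1\le t_0\le t .
\end{equation}
To see this, expand in $I$ by the Dyson series on an interval $[\tau,2\tau]$. As
$\|I\|\le C/\tau$ and $\|[K_0,I]\|\le C/\tau^2$, we get
$\|[K_0,U_K]\|\le C\tau^\varepsilon$ there. Then sum over dyadic intervals and interpolate.
If $B=\emptyset$ one can take $\varepsilon=0$.

\paragraph{Symbols.}
For $L\ge1$, let $S^m_L$ be the class of symbols with
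$|\partial_x^\beta\partial_p^\gamma a|\le C_{\beta,\gamma}L^{-|\beta|}\langle p\rangle^m$, and
let $a^w$ be the Weyl quantization. We use the semiclassical calculus with $h=1/L$
\cite[Chapters 4 and 9]{Zworski}. The operator $a^w$ maps $H^r$ to $H^{r-m}$. The symbol of
$a^wb^w-(ab)^w$ is in $L^{-1}S^{m+m'}_L$, and that of $i[T,a^w]-(v\cdot\nabla_xa)^w$ is in
$L^{-2}S_L^m$. The sharp G\aa rding inequality says that $a\ge0$ implies
$a^w\ge-CL^{-1}T^m$. It also holds for matrices \cite[Section 18.6]{Hormander}. Hence, if
$d_1,d_2\ge0$ and $e$ are in $S^1_L$ and $|e|^2\le d_1d_2$,
\begin{equation}\label{eq:garding}
 |\langle\phi,e^w\psi\rangle|^2\le\langle\phi,(d_1^w+CL^{-1}T)\phi\rangle\,
 \langle\psi,(d_2^w+CL^{-1}T)\psi\rangle .
\end{equation}
The constants depend on finitely many seminorms. For one-particle symbols which gain a factor
$\langle p\rangle^{-1}$ with each $p$-derivative, all these remainders gain one order.
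Finally, the kernel of $\omega_j$ is smooth and exponentially decaying off the diagonal. So
$\omega_j$ is $O(L^{-\infty})$ on every $H^r$ between cutoffs whose supports are at distance
$cL$.

If $J(x)$ is in $S^0_D$ and $|J(K-K')|\le C/D$, Duhamel's formula reads
\begin{equation}\label{eq:decouple}
 U_K(t,t_0)J-JU_{K'}(t,t_0)=-i\int_{t_0}^tU_K(t,r)\,(KJ-JK')\,U_{K'}(r,t_0)\,\dd r ,
\end{equation}
and $\|KJ-JK'\|\le C/D$. This bound is uniform in the energy because $|v_j|\le1$.

\paragraph{Heisenberg derivatives.}
We write $\HD=\partial_t+i[K(t),\cdot]$. Every observable below and its derivative are forms
on $H^{1/2}\cap\cD(|x|^{1/2})$. The identity
$\frac{\dd}{\dd t}\langle\phi_t,A\psi_t\rangle=\langle\phi_t,(\HD A)\psi_t\rangle$ for regular
solutions is justified as follows. Replace each $|x|^{-1}$ by $(|x|^2+\iota^2)^{-1/2}$,
integrate in time, and let $\iota\to0$. The forms converge strongly by dominated convergence.
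The solutions converge in $L^2$ by strong resolvent convergence. They stay bounded in
$H^\sigma\cap\cD(|x|)$ on bounded time intervals, because $\sigma$ can be chosen uniformly in
$\iota$. Hence they converge in the form norm.

\begin{lemma}\label{lm:arctan}
Let $\Theta=\re(X_t(x)\cdot p)+b_t(x)$, where $X,b$ are real and smooth,
$|\nabla X|\le\frac1{10}$, and $\nabla^2X$, $\nabla b$, $\partial_tX$,
$\langle x\rangle^{-1}\partial_tb$ are bounded. Suppose that $X$ is tangent to the planes on
which $K_0$ is singular. Then $R=(1+i\Theta)^{-1}$ is bounded on $H^r$ for $|r|\le1$,
preserves $\cD(|x|)$, and $\HD R=-iR(\HD\Theta)R$. Let $r\in\{\frac12,\sigma\}$ and suppose that
\begin{equation}\label{eq:holder}
 \forall y\in\R,\qquad
 \|e^{-iy\Theta}(\HD\Theta)e^{iy\Theta}-\HD\Theta\|_{\cB(H^r,H^{-r})}\le\varepsilon e^{|y|/4}.
\end{equation}
Then, in $\cB(H^r,H^{-r})$,
\[
 \HD\arctan\Theta=R^*(\HD\Theta)R+O(\varepsilon)=R(\HD\Theta)R^*+O(\varepsilon).
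\]
Condition \eqref{eq:holder} holds with
$\varepsilon=C\|[\Theta,\HD\Theta]\|_{\cB(H^r,H^{-r})}$.
\end{lemma}

\begin{proof}
By Gronwall's lemma, $e^{iy\Theta}$ has norm at most $Ce^{|y|/9}$ on $H^r$, $|r|\le1$, and on
$\cD(|x|)$. This gives the last assertion. It also gives the first ones, since
$R=\int_0^\infty e^{-y}e^{-iy\Theta}\dd y$. Next,
\[
 \HD\arctan\Theta=\frac12\int_\R e^{-|y|}\int_0^1
 e^{i\vartheta y\Theta}(\HD\Theta)e^{i(1-\vartheta)y\Theta}\,\dd\vartheta\,\dd y .
\]
Move $\HD\Theta$ to the right by \eqref{eq:holder}, here and in the integral formulas for
$R^*(\HD\Theta)R$ and $R(\HD\Theta)R^*$. All three equal
$(1+\Theta^2)^{-1}\HD\Theta+O(\varepsilon)$.
\end{proof}

\begin{lemma}\label{lm:virial}
Let $A=\re\sum_{j\in B}x_j\cdot p_j$, $J_D=\chi(|x_B|/D)$ and
$\Pi_E=\one_{[E,2E)}(H_{0,B})$. For $D\ge10$, $E\ge1$, $a=DE$ and every regular solution,
\[
 \frac1D\|\Pi_EJ_D\psi_t\|^2\le C\frac{\dd}{\dd t}\langle\psi_t,\arctan(A/a)\psi_t\rangle
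 +\frac Ca\|\psi_t\|^2+\frac C{a^2}\|\psi_t\|_{1/2}^2 ,
\]
where the derivative is taken at fixed $a$.
\end{lemma}

\begin{proof}
The Coulomb potentials are homogeneous, so $\HD A=H_{0,B}+O(1)\ge cT_B-C$. Also $[A,\HD A]$
is in $\cB(H^{1/2},H^{-1/2})$. By Lemma \ref{lm:arctan} with $\Theta=A/a$, the right-hand
side controls $a^{-1}\|T_B^{1/2}R\psi_t\|^2$. We have
$\|\Pi_ET_B^{\pm1/2}\|\le CE^{\pm1/2}$ and $\|T_B^{-1/2}J_DAT_B^{-1/2}\|\le CD$. Writing
$\psi=R\psi+ia^{-1}AR\psi$, we obtain $\|\Pi_EJ_D\psi\|\le CE^{-1/2}\|T_B^{1/2}R\psi\|$.
\end{proof}

Strong limits will come from the following remark, proven by expanding the square of a
difference. Let $\varphi_t$ be vectors whose norms converge, and let
$\phi_t=U_{K'}(t,t_0)\varphi_{t_0}$. If
\begin{equation}\label{eq:cauchy}
 \lim_{t_0\to\infty}\sup_{t\ge t_0}
 |\langle\phi_t,\varphi_t\rangle-\langle\phi_{t_0},\varphi_{t_0}\rangle|=0,
\end{equation}
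then $U_{K'}(t)^*\varphi_t$ converges. The test solution $\phi_t$ only runs forward in time,
so \eqref{eq:growth} applies to it.

\section{Propagation Estimates}\label{sec:prop}

In this section $K$ is a comparison Hamiltonian, and inequalities are meant for large $t$.
We first show that electrons far from the nucleus are rarely close to each other.

\begin{lemma}\label{lm:pairs}
There is $\eta\in(0,\frac14)$ with the following property. Set
$k_{ij}=\chi(|x_i-x_j|/t^\eta)\,\theta(|x_i|/\sqrt t)$. For every coupled pair and every
regular solution,
\[
 \int_\tau^{2\tau}\|k_{ij}\psi_t\|_{1/2}\,\dd t\le C\tau^{1-\eta}\|\psi_\tau\|_\sigma .
\]
If $i,j\notin B$, the factor $\theta$ can be omitted.
\end{lemma}

\begin{proof}
Let $m_{ij}=\langle x_i-x_j\rangle^{-1}$. We first prove, by induction on $|\Gamma|\ge2$, that
for some $\eta_\Gamma>0$ and all $i\ne j$ in $\Gamma$,
\begin{equation}\label{eq:isolated}
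 \frac1\tau\int_0^\tau\|m_{ij}\varphi_t\|^2\dd t\le C\tau^{-\eta_\Gamma}\|\varphi\|_\sigma^2,
 \qquad\varphi_t=e^{-itH^\circ_\Gamma}\varphi .
\end{equation}
Let $\bar x$ be the mean of the $x_j$, and put $A=\re\sum(x_j-\bar x)\cdot p_j$,
$a=\sqrt\tau$, $\Theta=A/a$. Then
\[
 \HD A=g(p)+\sum_{i<j}W_{ij},\qquad g=\frac1{|\Gamma|}\sum_{i<j}(v_i-v_j)\cdot(p_i-p_j)\ge0 .
\]
Conjugation by $e^{iy\Theta}$ multiplies $W_{ij}$ by $e^{\pm y/a}$ and moves $p$ by at most
$(e^{|y|/a}-1)|p|$. Since $|g|+|\nabla g|\le CT$ and
$\min(T,T^2/a)\le a^{1-2\sigma}T^{2\sigma}$, condition \eqref{eq:holder} holds with $r=\sigma$
and $\varepsilon=Ca^{-2\sigma}$. Therefore
\[
 \frac1\tau\int_0^\tau\sum_{i<j}\langle R\varphi_t,W_{ij}R\varphi_t\rangle\,\dd t
 \le C\tau^{\frac12-\sigma}\|\varphi\|_\sigma^2 .
\]
Take $D=\tau^{(2\sigma-1)/4}$ and a partition of unity $1=J+\sum_SJ_S$ in $S^0_D$. On
$\supp J$ all mutual distances are at most $CD$, and on $\supp J_S$ the nonempty groups $S$
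and $\Gamma\setminus S$ are at distance at least $cD$. We have $J^2\le CDW_{ij}$. The vector
$J(1-R)\varphi=iJ\Theta R\varphi$ is $O(D/a)\|\varphi\|_{1/2}$ in $H^{-1/2}$ and
$O(1)\|\varphi\|_{1/2}$ in $H^{1/2}$. So the mean of $\|J\varphi_t\|^2$ is at most
$CD\tau^{1/2-\sigma}\|\varphi\|_\sigma^2$. If $S$ separates $i$ from $j$, then
$m_{ij}J_S=O(1/D)$. Otherwise \eqref{eq:decouple} gives, for $0\le r\le\sqrt D$,
\[
 \|m_{ij}J_S\varphi_{t+r}\|\le
 \|m_{ij}e^{-ir(H^\circ_S+H^\circ_{\Gamma\setminus S})}J_S\varphi_t\|+CD^{-1/2}\|\varphi\| .
\]
Average the square over $r$, using the induction hypothesis, and then over $t$. This proves
\eqref{eq:isolated}.

Now consider $K$ and let $D=\sqrt\tau$. If $|x_i|\ge D$ and $|x_i-x_j|\le D/2$, one of $N+1$
shells of equal width between the radii $D/4$ and $D/2$ contains no electron. This region is
thus covered by cutoffs $J_S$ in $S^0_D$, with $i,j\notin S$, on whose supports the electrons
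outside $S$ are at distance at least $cD$ from the origin and from those of $S$. There $K$
differs by $O(1/D)$ from a Hamiltonian in which $i,j$ belong to an isolated cluster. The same
averaging, with \eqref{eq:isolated} and \eqref{eq:growth}, gives for some $\eta_0>0$
\[
 \int_\tau^{2\tau}\|\one_{|x_i|\ge\sqrt\tau}\,m_{ij}\psi_t\|^2\dd t
 \le C\tau^{1-\eta_0}\|\psi_\tau\|_\sigma^2 .
\]
If $i,j\notin B$, only $I$ has to be removed and no cutoff is needed. We conclude with
$k_{ij}\le Ct^\eta m_{ij}$ and
$\|k_{ij}\psi\|_{1/2}\le C\|k_{ij}\psi\|^{1-1/(2\sigma)}\|\psi\|_\sigma^{1/(2\sigma)}$.
\end{proof}

We call a family of forms $\mathcal R(t)$ \emph{negligible} if, for some $c>0$,
\[
 |\langle\phi,\mathcal R(t)\psi\rangle|\le Ct^{-1-c}\|\phi\|_\sigma\|\psi\|_\sigma
 +Ct^{-1+\frac\eta2}\sum_{\text{coupled}}
 \big(\|k_{ij}\phi\|_{1/2}\|\psi\|_{1/2}+\|\phi\|_{1/2}\|k_{ij}\psi\|_{1/2}\big).
\]
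Let $\phi_t,\psi_t$ be regular solutions for Hamiltonians in which these pairs are coupled.
By Lemma \ref{lm:pairs} and \eqref{eq:growth}, there is $c'>0$ such that
\begin{equation}\label{eq:negl}
 \int_{t_0}^\infty|\langle\phi_t,\mathcal R(t)\psi_t\rangle|\,\dd t
 \le Ct_0^{-c'}\|\phi_{t_0}\|_\sigma\|\psi_{t_0}\|_\sigma .
\end{equation}
The next lemma expresses the conservation of the null energy in collisions. We put
$L=t^{1-\eta/2}$ and $n_j=\omega_j-\hat x_j\cdot p_j$.

\begin{lemma}\label{lm:conserv}
Let $G_j(t,x)$ be real, with $|\partial_{t,x}^\beta G_j|\le C_\beta L^{-|\beta|}$. Suppose
that $G_j=0$ for $|x_j|\le L$ and that $G_i=G_j$ when $x_i=x_j$. Set
$G_{ij}=\frac12(G_i+G_j)$ and
\[
 \cE_G:=\sum_j\re\big(G_j\omega_j-G_j\hat x_j\cdot p_j\big)+\sum_{\text{coupled}}G_{ij}W_{ij}.
\]
Then $\HD\cE_G-\big(\sum_j(\partial_t+v\cdot\nabla_x)(G_jn_j)\big)^w$ is negligible.
\end{lemma}

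\begin{proof}
Applied to the first sum, $\partial_t+i[T,\cdot]$ gives the stated symbol up to $O(L^{-2})$ in
$\cB(H^{1/2},H^{-1/2})$. The function $I$ and the parts of the external potentials outside
$|x_j|\le L/4$ have gradients $O(L^{-2})$. The parts inside $|x_j|\le L/2$ contribute
$O(L^{-\infty})$. A direct computation shows that a coupled pair, with $W=W_{ij}$, contributes
\begin{equation}\label{eq:pairterms}
 (\partial_tG_{ij})W+(G_i\hat x_i\cdot\nabla_i+G_j\hat x_j\cdot\nabla_j)W
 +\sum_l\re\big(W\,i[\omega_l,\tilde G_l]\big)+i[\omega_i-\omega_j,f].
\end{equation}
Here $f=\frac12(G_j-G_i)W$, $\tilde G_l=G_l$ for $l\in\{i,j\}$, and $\tilde G_l=G_{ij}$
otherwise.

The first two terms are functions bounded by $CL^{-1}W$ which vanish when
$|x_i|,|x_j|\le L$. They are thus bounded by $CL^{-1}(t^{-\eta}+k_{ij}^2W)$, which is
negligible. In the last two terms, split $W$ smoothly into three parts.

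The first part is supported in $|x_i-x_j|\ge t^\eta/2$. Its contribution is
$O(L^{-1}t^{-\eta})$, because $|G_i-G_j|\le C\min(1,|x_i-x_j|/L)$.

The second part is supported in $|x_i-x_j|\le t^\eta$, $|x_i|\le3\sqrt t$. This set is at
distance $cL$ from the supports of $G_i$ and $G_j$, so the contribution is $O(L^{-\infty})$.

The third part is supported where $k_{ij}=1$. There $|f|\le C/L$ and $|\nabla f|\le CW/L$. By
Hardy's inequality and interpolation, $f$ is a multiplier of $H^{1/2}$ with norm $O(1/L)$.
Also $[\omega_l,\tilde G_l]=O(1/L)$ on $H^{1/2}$. The contribution therefore has the form
$L^{-1}\re(k_{ij}\mathcal O)$ with $\mathcal O$ bounded in $\cB(H^{1/2},H^{-1/2})$.
\end{proof}

We now choose the weights in \eqref{eq:idea}. The null energy of an electron moving radially
with velocity $s\in(-1,1)$ is
\[
 \nu(s):=\sqrt{\frac{1-s}{1+s}},\qquad\text{and}\qquad\nu'\le-\tfrac12 .
\]
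Let $a$ be smooth on $(0,\infty)$, equal to $s^{3/2}$ on $(0,\frac12]$, constant on
$[\frac34,\infty)$, and such that $0\le sa'\le\frac32a$. Let $c(s)=\int_0^sa'\nu$. For one
electron, write $v_r=\hat x\cdot v$, let $v_\perp,p_\perp$ be the components orthogonal to
$x$, and let $\mu=\langle p_\perp\rangle$. Then
\begin{equation}\label{eq:d}
 d:=-t(\partial_t+v\cdot\nabla_x)\big(a(s)n-c(s)\big)
 =-a'(s)(v_r-s)(n-\nu(s))+\frac{a(s)}s\,\omega|v_\perp|^2 .
\end{equation}

\begin{lemma}\label{lm:d}
We have $d\ge0$. For $s$ in a compact subset of $(0,\frac12]$ and all $p$,
\[
 |v_r-s|^2+\omega|v_\perp|^2\le Cd,\qquad|n-\nu(s)|\le C(\sqrt d+d).
\]
\end{lemma}

\begin{proof}
Since $\omega=\mu(1-v_r^2)^{-1/2}$, we have $n=\nu(v_r)+e$ with $e=(\mu-1)\nu(v_r)\ge0$.
Moreover $\omega|v_\perp|^2=(1+v_r)(1+\mu^{-1})e$. Hence
\[
 d\ge a'(v_r-s)\big(\nu(s)-\nu(v_r)\big)+\Big(\frac as(1+v_r)-a'(v_r-s)\Big)e .
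\]
The first term is at least $\frac12a'|v_r-s|^2$. The coefficient of $e$ is affine in $a'$. It
is nonnegative for $a'=0$, and at least $a/(2s)$ for $a'=3a/(2s)$. This proves $d\ge0$ and
the first bound. For the second, $|\nu(v_r)-\nu(s)|$ is at most $C|v_r-s|$ if
$|v_r-s|\le\frac14$, and at most $Cd$ otherwise.
\end{proof}

Let $\theta_j=\theta(|x_j|/L)$ and $G_j=\theta_ja(s_j)$. Define
\[
 \Phi:=\cE_G-\sum_j\theta_jc(s_j),\qquad Q:=\sum_j(\theta_jd_j)^w+C_0L^{-1}T,
\]
with $C_0$ so large that $Q\ge L^{-1}T$.

\begin{prop}\label{prop:null}
We have $\Phi\ge-C-CL^{-1}T$. There is $c'>0$ such that, for regular solutions and $t\ge t_0$,
\[
 \langle\psi_t,\Phi\psi_t\rangle+\int_{t_0}^t\langle\psi_r,Q\psi_r\rangle\frac{\dd r}r
 \le\langle\psi_{t_0},\Phi\psi_{t_0}\rangle+Ct_0^{-c'}\|\psi_{t_0}\|_\sigma^2 .
\]
\end{prop}

\begin{proof}
The lower bound follows from $n_j\ge0$, $W_{ij}\ge0$ and G\aa rding's inequality. The terms of
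$\HD\Phi$ in which $\theta_j$ is differentiated have size
$L^{-1}(L/t)^{3/2}\omega_j=t^{-1-\eta/4}\omega_j$. By Lemma \ref{lm:conserv} and \eqref{eq:d},
$\HD\Phi+Q/t$ is negligible. We integrate and use \eqref{eq:negl}.
\end{proof}

This estimate lets us separate the escaping electrons from the others. Given $B$ and
$0<\epsilon<\frac18$, set $K_l=H_B(t)+H_F^\circ+I_l$ for $l=1,2$, where
\[
 I_1=\chi(|u_B|)\sum_{j\in F}\Big[\theta(s_j/\epsilon)\Big(V_t(x_j)-\frac z{|x_j|}\Big)
 +\sum_{i\in B}\theta(|u_i-u_j|/\epsilon)W_{ij}\Big],\qquad I_2=I_1|_{x_B=0}.
\]
Then $K_1=H$ where $|u_B|\le\epsilon$ and $s_j\ge3\epsilon$ for all $j\in F$.

\begin{prop}\label{prop:speed}
For every comparison Hamiltonian there is a spectral measure $P_K$ on $[0,\frac12]^N$ such
that, for continuous $f$,
\[
 \slim_{t\to\infty}U_K(t)^*f\big(\min(s_1,\tfrac12),\dots,\min(s_N,\tfrac12)\big)U_K(t)=\int f\,\dd P_K .
\]
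Say that a solution has \emph{type} $(B,\epsilon)$ if its spectral measure is carried by the
set where $s_j=0$ for $j\in B$ and $s_j>4\epsilon$ for $j\in F$. Every solution of type
$(B,\epsilon)$ for one of $H,K_1$ is asymptotic to a solution for the other.
\end{prop}

\begin{proof}
Call $J=\prod_jf_j(s_j)$ admissible if the $f_j$ are smooth with values in $[0,1]$, their
derivatives are compactly supported in $(0,\frac12)$, and any two of them are equal or have
disjoint supports. We show that $U_{K'}(t)^*JU_K(t)$ converges strongly in two cases. In the
first, $K'=K$. In the second, $\{K,K'\}=\{H,K_1\}$ and $J$ is supported where
$|u_B|\le\epsilon/2$ and $s_j\ge7\epsilon/2$ for $j\in F$.

This is enough. Admissible functions include $1$ and separate the points of $[0,\frac12]^N$,
so the first case and the Stone--Weierstrass theorem give $P_K$. In the second case we can take
$J=1$ on the set defining the type.

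The functions $G_j=\partial_{s_j}J/\nu'(s_j)$ satisfy the assumptions of Lemma
\ref{lm:conserv}. Set
\[
 \tilde J:=J+\cE_G-\sum_jG_j\nu(s_j).
\]
In the second case we use the coupled pairs and the derivative $\HD$ of $K_1$. The difference
$H-K_1$ is supported at distance $ct$ from $\supp J$ and contributes $O(t^{-\infty})$. In
$\HD\tilde J$, the derivative of $J$ cancels against that of the factors $\nu(s_j)$. Up to a
negligible form, what remains has the symbol
\[
 \frac1t\sum_{i,j}(\partial_{s_i}G_j)(v_{r,i}-s_i)(n_j-\nu(s_j))
 -\frac1t\sum_j\frac{G_j}{s_j}\omega_j|v_{\perp,j}|^2 .
\]
In each term $s_i$ and $s_j$ lie in a compact subset of $(0,\frac12)$. By Lemma \ref{lm:d} the
symbol is bounded by $Ct^{-1}\sum\theta_jd_j$. Lemma \ref{lm:d} and \eqref{eq:garding} thus
give, up to negligible forms,
\begin{equation}\label{eq:bilinear}
 |\langle\phi,(\HD\tilde J)\psi\rangle|+\frac1t|\langle\phi,(\tilde J-J)\psi\rangle|
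 \le\frac Ct\langle\phi,(1+Q)\phi\rangle^{1/2}\langle\psi,Q\psi\rangle^{1/2}.
\end{equation}
For the first term on the left, $1+Q$ can be replaced by $Q$.

Let $\psi_t$ be a regular solution for $K$, and $\phi_t=U_{K'}(t,t_0)J\psi_{t_0}$. Then
$\|\phi_{t_0}\|_\sigma\le C_\varepsilon t_0^\varepsilon$. Let $\Phi'$ be the observable $\Phi$
of $K'$. A potential $W_{ij}$ which occurs in $\Phi'$ but not in $\Phi$ is $O(1/t)$ on
$\supp J$. G\aa rding's inequality therefore gives $J\Phi'J\le\Phi+C+CL^{-1}T$. By Proposition
\ref{prop:null}, $\int_{t_0}^\infty\langle\phi_t,Q\phi_t\rangle\dd t/t$ is bounded uniformly in
$t_0$, whereas the same integral for $\psi_t$ tends to $0$.

Put $y(t)=\langle\phi_t,J\psi_t\rangle$ and $\tilde y(t)=\langle\phi_t,\tilde J\psi_t\rangle$.
By \eqref{eq:bilinear} and \eqref{eq:negl}, as $t_0\to\infty$,
\[
 \int_{t_0}^\infty|\tilde y'(t)|\,\dd t\to0,\qquad
 \sup_{t\ge t_0}\int_t^{2t}|y-\tilde y|\frac{\dd r}r\to0 .
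\]
Since $|y'(t)|\le C/t$, it follows that $\sup_{t\ge t_0}|y(t)-y(t_0)|\to0$. This is
\eqref{eq:cauchy} for $\varphi_t=J\psi_t$. The same argument with $K'=K$, $\phi_t=\psi_t$ and
the admissible function $J^2$ shows that $\|J\psi_t\|$ converges.
\end{proof}

Our next goal is to replace $K_1$ by $K_2$. A solution is \emph{slow} if
$\|\one_{|x_B|\ge\epsilon t}\psi_t\|\to0$ for all $\epsilon>0$. Slow solutions need not be
regular, but their momenta are tight on average.

\begin{lemma}\label{lm:tight}
For every slow solution of norm $1$ and $\Lambda\ge4$,
\[
 \Mean\big(\|\one_{|p_B|\ge\Lambda}\psi_t\|^2\big)\le C\Lambda^{-1/2}.
\]
Let $\Theta_t$ be self-adjoint operators such that, for small $\epsilon$ and all $\Lambda\ge1$,
\begin{equation}\label{eq:smallop}
 \limsup_{t\to\infty}\|\Theta_t\,\chi(|x_B|/\epsilon t)\one_{|p_B|\le\Lambda}\|\le C\epsilon\Lambda .
\end{equation}
Then $\Mean(\|\psi_t-(1+i\Theta_t)^{-1}\psi_t\|^2)=0$.
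\end{lemma}

\begin{proof}
Let $\psi_t$ first be regular, not necessarily slow, and let $E_0\ge2$. Fix a dyadic number
$a$. Apply Lemma \ref{lm:virial} with $D=\epsilon t$ and $E=a/D$, for
$10/\epsilon\le t\le2a/(\epsilon E_0)$. Integrating over these times and using
\eqref{eq:growth},
\[
 \int\|\Pi_{a/\epsilon t}J_{\epsilon t}\psi_t\|^2\frac{\dd t}t
 \le C(\epsilon+E_0^{-1})+C_{\psi,\epsilon}a^{-1/2}.
\]
Sum over dyadic $a\le\tau^2$. For $t\le\tau$, the omitted energies above $E_0$ exceed $\tau$
and contribute $o(1)$ by \eqref{eq:growth}. Thus
$\Mean(\|\one_{H_{0,B}\ge E_0}J_{\epsilon t}\psi_t\|^2)\le C(\epsilon+E_0^{-1})$, and this extends
to all solutions by density. For a slow solution we drop $J_{\epsilon t}$ and let
$\epsilon\to0$. Taking $E_0=\sqrt\Lambda$ and using $|p_B|\le CH_{0,B}$ gives the first claim.
For the second, approximate $\psi_t$ by $J_{\epsilon t}\one_{|p_B|\le\Lambda}\psi_t$, let
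$\epsilon\to0$, and then let $\Lambda\to\infty$.
\end{proof}

We need a second monotone observable. Let $\delta\in(0,\frac14)$ be small,
$\varepsilon=t^{-\delta}$ and
$\omega_\varepsilon(p)=\langle p\rangle-1+\frac\varepsilon2|p|^2$. Let $q$ be the inverse of
the map $\nabla\omega_\varepsilon$. Let $\zeta\le4$ be smooth and nondecreasing, equal to $s$
on $[0,3]$ and constant on $[4,\infty)$. Define
\[
 h(s)=\int_0^s|q(\zeta(r)\hat x)|\,\dd r,\qquad b(t,x,p)=\zeta(s)\hat x\cdot p-h(s).
\]
For $s\le3$, $h$ is the Legendre transform of $\omega_\varepsilon$ at $u$. We set
$m(y)=|y|^2/\langle y\rangle^2$ and
\[
 \Psi=\sum_{j\in B}\big(\theta(|x_j|/t^{3/4})\,b(t,x_j,p_j)\big)^w,\qquad
 \Psi'=\sum_{j=1}^Nb(t,x_j,p_j)^w .
\]

\begin{lemma}\label{lm:Psi}
If $\delta$ is small enough, there is $\eta'\in(0,\eta)$ such that, for
$0\le\kappa\le\frac14$,
\begin{equation}\label{eq:Psi}
 t\HD\Psi+\kappa\Psi\ge c\kappa\sum_{j\in B}m(u_j)-Ct^{-\eta'}T^{2\sigma},\qquad
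 \|[\Psi,t\HD\Psi]\|_{\cB(H^{1/2},H^{-1/2})}\le Ct^{-1/2}.
\end{equation}
If $B=\emptyset$, then $\Psi'-T+N\le Ct^{-\eta'}T^{2\sigma}$ and
\begin{equation}\label{eq:Psiprime}
 t\HD\Psi'+\kappa(\Psi'-T+N)\ge\frac1{16}\sum_jm(v_j-u_j)^w-Ct^{-\eta'}T^{2\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\dot b=t(\partial_t+v\cdot\nabla_x)b$ and
$\mathrm{err}=C\varepsilon^{2\sigma-1}\omega^{2\sigma}$. We claim that
\begin{equation}\label{eq:symb}
 \dot b+\kappa b\ge\tfrac1{16}m(v-u)+\kappa(\omega-1)-\mathrm{err},\qquad b\le\omega-1+\mathrm{err}.
\end{equation}

Let $s\le3$, $q=q(u)$ and $e=(p-q)\cdot(v+\varepsilon p-u)$. The Hessian of
$\omega_\varepsilon$ lies between $\varepsilon$ and $2$, so
\[
 e\ge\varepsilon|p-q|^2,\qquad e\ge\tfrac12|v+\varepsilon p-u|^2,\qquad e\ge\omega_\varepsilon(p)-b\ge0 .
\]
Since $\partial_\varepsilon h=-\frac12|q|^2$,
\[
 \dot b=e-\varepsilon p\cdot(p-q)-\tfrac12\delta\varepsilon|q|^2\ge\tfrac12e-2\varepsilon|p|^2 .
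\]
This gives \eqref{eq:symb} with the error $3\varepsilon|p|^2$, which suffices if
$\varepsilon\omega\le1$. If $\varepsilon\omega\ge1$, every term of \eqref{eq:symb} is
$O(\omega)$ and is absorbed in $\mathrm{err}$.

Let $s\ge3$. Then $h'\ge2/\varepsilon$ and $2/\varepsilon\le h\le sh'$. Also
$|\varepsilon\partial_\varepsilon h|\le h$, because $|\varepsilon\partial_\varepsilon q|\le|q|$.
Hence
\[
 \dot b+\kappa b\ge h'\big(s-1-(\delta+\kappa)s\big)-C\omega\ge\varepsilon^{-1}-C\omega,
 \qquad b\le4\omega-2/\varepsilon .
\]
Young's inequality gives \eqref{eq:symb}.

Differentiating the cutoff in $\Psi$ adds $\theta'|x|t^{-3/4}\omega v_r^2\ge0$ and a term
$O(t^{-1/4}\omega)$. Moreover $m(v-u)+\kappa(\omega-1)\ge c\kappa m(u)$. We now apply
G\aa rding's inequality in $S^{2\sigma}_{t^{3/4}}$. The seminorms involved are $O(t^{C\delta})$,
which is harmless for small $\delta$. The only part of the symbols which is unbounded in $x$ is
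a multiple of $s$ with the favourable sign, and we truncate it first.

The external potentials and $I$ contribute $O(t^{-3/2})$ to $\HD\Psi$. The vector field
$X=\theta\zeta\hat x$ is the gradient of a convex function, so
\begin{equation}\label{eq:repulsive}
 i[W_{ij},\Psi]=\alpha\frac{(X(x_i)-X(x_j))\cdot(x_i-x_j)}{|x_i-x_j|^3}\ge0 .
\end{equation}
The same holds for $\Psi'$, with no cutoff. This proves the three inequalities.

The one-particle part of $[\Psi,t\HD\Psi]$ has order $1$ and size $t^{C\delta-3/4}$. For the
pairs, both $X$ and $(X\cdot\nabla)X$ are Lipschitz, with constants $Ct^{-1}$ and $Ct^{-7/4}$.
Hence $|[\Psi,[\Psi,W_{ij}]]|\le Ct^{-7/4}W_{ij}$.
\end{proof}

\begin{prop}\label{prop:second}
Every slow solution for one of $K_1,K_2$ is asymptotic to a solution for the other.
\end{prop}

\begin{proof}
Let $\{K,K'\}=\{K_1,K_2\}$, $\kappa=\eta'/4$ and $0<\rho\le1$. Set $\Theta=\rho t^\kappa\Psi$ and
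$R=(1+i\Theta)^{-1}$. By \eqref{eq:Psi}, for a suitable $C$,
\[
 P:=\HD\Theta+Ct^{\kappa-1-\eta'}T^{2\sigma}\ge c\rho t^{\kappa-1}\sum_{j\in B}m(u_j),
\]
and $[\Theta,\HD\Theta]=O(t^{2\kappa-3/2})$. The derivatives $\HD\Theta$ for $K$ and $K'$ differ
by $O(t^{\kappa-2})$. Lemma \ref{lm:arctan} and \eqref{eq:growth} give, for regular solutions
of either equation,
\[
 \int_{t_0}^\infty\big(\langle R\psi_t,PR\psi_t\rangle+\langle R^*\psi_t,PR^*\psi_t\rangle\big)\dd t
 \le2\pi\|\psi_{t_0}\|^2+Ct_0^{-c}\|\psi_{t_0}\|_\sigma^2 .
\]
If $\psi_t$ and $\phi_t$ are regular solutions for $K$ and $K'$,
\[
 \frac{\dd}{\dd t}\langle\phi_t,R\psi_t\rangle
 =-i\langle R^*\phi_t,(\HD\Theta)R\psi_t\rangle+i\langle\phi_t,(K'-K)R\psi_t\rangle .
\]
We have $|K'-K|^2\le Ct^{-2}\sum_{j\in B}m(u_j)\le C_\rho t^{-1-\kappa}P$. So both terms are
integrable by the Cauchy--Schwarz inequality, and \eqref{eq:cauchy} holds for
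$\varphi_t=R\psi_t$. Likewise $\|R\psi_t\|^2=\re\langle\psi_t,R\psi_t\rangle$ converges. Hence
$U_{K'}(t)^*RU_K(t)$ converges strongly. It remains to show that, for a slow solution of norm $1$,
\begin{equation}\label{eq:Rone}
 \lim_{\rho\to0}\limsup_{t\to\infty}\|(1-R)\psi_t\|=0 .
\end{equation}

Write $\langle\cdot\rangle_t$ for the expectation in $\psi_t$. Apply Lemma \ref{lm:arctan} to
$\Theta+1$. Apply it also to $\rho t_0^\kappa\Psi-1$, using \eqref{eq:Psi} with $\kappa$
replaced by $0$. For $t\ge t_0$ we obtain
\begin{align}
 \langle\arctan(\Theta+1)\rangle_t&\ge\langle\arctan(\Theta+1)\rangle_{t_0}-o(1),\label{eq:fw}\\
 \langle\arctan(\rho t_0^\kappa\Psi-1)\rangle_t&\ge\langle\arctan(\Theta-1)\rangle_{t_0}-o(1).\label{eq:bw}
\end{align}
Here $o(1)\to0$ as $t_0\to\infty$, uniformly in $t$ and $\rho$. This holds for regular
solutions, and then for all solutions because the observables are bounded.

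Letting $\rho\to0$ and then $t_0\to\infty$ in \eqref{eq:fw} gives
\[
 \liminf_{\rho\to0}\liminf_{t\to\infty}\langle\arctan(\Theta+1)\rangle_t\ge\frac\pi4 .
\]
The operators $\Psi$ satisfy \eqref{eq:smallop}. By Lemma \ref{lm:tight}, the left-hand side of
\eqref{eq:bw} tends to $-\pi/4$ along a sequence $t\to\infty$. Hence
$\limsup_{t\to\infty}\langle\arctan(\Theta-1)\rangle_t\le-\pi/4$. Finally,
\[
 \frac\pi2-\arctan(y+1)+\arctan(y-1)=\arctan\frac{y^2}2\ge c\,\Big|1-\frac1{1+iy}\Big|^2,
\]
and \eqref{eq:Rone} follows.
\end{proof}

\section{Wave Operators}\label{sec:wave}

The propagator of $K_2$ is a tensor product. We first treat the factor which describes the
escaping electrons.

\begin{prop}\label{prop:free}
Let $K=T+W+I$ be a comparison Hamiltonian with $B=\emptyset$ and $W=\sum_{i<j}W_{ij}$. Let
$S(t)=tT+\int_1^t(W(rv)+I(r,rv))\dd r$. Then $\Omega=\slim U_K(t)^*e^{-iS(t)}$ exists and is
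unitary, and $U_K(t)^*f(u)U_K(t)\to\Omega f(v)\Omega^*$ strongly for bounded continuous $f$.
\end{prop}

\begin{proof}
Consider first any comparison Hamiltonian with $B=\emptyset$, and a regular solution. Let
$\kappa=\eta'/4$ and $g(t)=\sum_j\langle\psi_t,m(v_j-u_j)^w\psi_t\rangle+C/t$, with $C$ so large
that $g\ge1/t$. By Lemma \ref{lm:Psi}, the expectation of $t^\kappa(\Psi'-K_0+N)$ is bounded
from above. By Lemma \ref{lm:pairs}, $t^{\kappa-1}\langle\psi_t,W_{ij}\psi_t\rangle$ is
integrable for coupled pairs. Since $\HD K_0=O(t^{-2})$, \eqref{eq:Psiprime} gives
$\int_1^\infty t^{\kappa-1}g(t)\dd t<\infty$. For $J$ in $C_0^\infty(\R^{3N})$, G\aa rding's
inequality yields
\begin{equation}\label{eq:cook}
 t^2\|(\HD J(u))\psi_t\|^2+\|(J(u)-J(v))\psi_t\|^2\le Cg(t).
\end{equation}
So $\|(\HD J(u))\psi_t\|$ is integrable. Hence $U_{K'}(t)^*J(u)U_K(t)$ converges strongly
whenever $K=K'$ on $\supp J(u)$. Taking $K'=K$ defines the spectral measure $P$ of the
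asymptotic velocity on $\R^{3N}$. Its total mass is the identity, by \eqref{eq:cook} and
$|v_j|\le1$. By density, $\Mean(\|(J(u)-J(v))\psi_t\|^2)=0$ for all solutions.

Let $\Gamma$ be a cluster of $K_0$ with $n\ge2$ electrons. We claim that $P$ vanishes on the set
where all the $u_j$, $j\in\Gamma$, coincide. By convexity, the internal energy
\[
 E=H^\circ_\Gamma-n\Big\langle\frac1n\sum_{j\in\Gamma}p_j\Big\rangle
\]
satisfies $E\ge W_{ij}$ for $i,j\in\Gamma$. It commutes with $K_0$, and $[E,I]=O(t^{-2})$. With
$f(y)=y/(1+y)$, the quantity $\langle\psi_t,f(E)\psi_t\rangle$ therefore converges at the rate
$O(1/t)$. Suppose that $\psi_t$ belongs to the coincidence set. Its momenta are tight, uniformly
in $t$, by \eqref{eq:growth} with $\varepsilon=0$ and density. It follows that
$\Mean(\|\one_{|p_i-p_j|\ge\epsilon}\psi_t\|^2)=0$ for $i,j\in\Gamma$ and $\epsilon>0$. Hardy's
inequality gives $\|E\varphi\|\le C\sum_{i,j\in\Gamma}\||p_i-p_j|\varphi\|$, so the limit is $0$.
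As $f$ is operator monotone, $\langle\psi_t,f(W_{ij})\psi_t\rangle\le C/t$. Thus
$\limsup_t\|\one_{|u_i-u_j|\le\epsilon}\psi_t\|^2\le C\epsilon$ for every $\epsilon$, which forces
$\psi_t=0$.

Return to the Hamiltonian of the statement. For $w\in\R^{3N}$, group the indices according to
the values $w_j$. There are a neighbourhood $\mathcal O$ of $w$ and a comparison Hamiltonian
$K^w$ with these clusters such that $K^w=K$ for $u\in\mathcal O$. We can take $I^w$ compactly
supported in $u$. By the first paragraph, each solution with asymptotic velocity in $\mathcal O$
for one of $K,K^w$ is asymptotic to a solution for the other. By the claim and a countable
covering, $P$ is carried by the points with distinct components.

For such a point, $K^w=T+I^w$. Let $S^w(t)=tT+\int_1^tI^w(r,rv)\dd r$. For a Schwartz function
$\varphi$, let $\varphi_t$ be either $U_{K^w}(t)\varphi$ or $e^{-iS^w(t)}\varphi$. For both
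evolutions the Heisenberg derivative of $x-tv$ is $O(1/t)$, so
$\|(u-v)\varphi_t\|=O(t^{-1}\log t)$. Duhamel's formula gives
\[
 \|(e^{ik\cdot u}-e^{ik\cdot v})\varphi_t\|\le|k|\,\|(u-v)\varphi_t\|+C|k|^2/t .
\]
By Fourier transformation, $\|(I^w(t,x)-I^w(t,tv))\varphi_t\|=O(t^{-2}\log t)$. Cook's argument
applies in both directions. So $\slim U_{K^w}(t)^*e^{-iS^w(t)}$ is unitary and maps $v$ to the
asymptotic velocity. Since $S^w=S$ for $v\in\mathcal O$, the limit $\Omega$ exists on
$\operatorname{Ran}\one_{\mathcal O}(v)$ and maps it onto $\operatorname{Ran}P(\mathcal O)$. Both
families of subspaces are total.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $B$ and $\epsilon$. Asymptotic solutions have the same type. By Propositions
\ref{prop:speed} and \ref{prop:second}, being asymptotic is therefore a unitary correspondence
between the solutions of type $(B,\epsilon)$ for $H$ and those for $K_2$. Apply Proposition
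\ref{prop:free} to $H_F^\circ+I_2$. Its phase equals $S_B$ where $|v_j|>4\epsilon$ for all
$j\in F$. The solutions of type $(B,\epsilon)$ for $K_2$ are thus exactly those asymptotic to
\[
 \big(U_{B,t}\otimes e^{-iS_B(t)}\big)\varphi,\qquad
 \varphi\in\cH_B\otimes\operatorname{Ran}\prod_{j\in F}\one_{|v_j|>4\epsilon},
\]
and every such $\varphi$ occurs. Let $\epsilon\to0$. We find that $\Omega_B$ exists, and that
its range consists of the initial data of the solutions carried by
$\{s\mid s_j=0\Leftrightarrow j\in B\}$. These sets partition $[0,\frac12]^N$, which gives
orthogonality and completeness. The last assertion follows from Proposition \ref{prop:free} and
the definition of $\cH_B$.
\end{proof}

For the corollary, let $\cH_*$ be the space $\cH_B$ with $B=\{1,\dots,N\}$. We need to know
that in its states the distant electrons have small velocity.

\begin{lemma}\label{lm:far}
For $\psi\in\cH_*$ of norm $1$ and $\varrho\ge1$, we have
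$\Mean(\|v_j\,\theta(|x_j|/\varrho)U_t\psi\|^2)\le C/\varrho$.
\end{lemma}

\begin{proof}
Let $\theta_j=\theta(|x_j|/\varrho)$ and $A=\re\sum_j\theta_j^2x_j\cdot p_j$. The pair terms in
$\HD A$ are nonnegative as in \eqref{eq:repulsive}, and the external potentials contribute
$O(1/\varrho)$. The one-particle G\aa rding inequality gives
$\HD A\ge\sum_j\theta_j|v_j|^2\theta_j-C/\varrho$. On a dyadic interval $[\tau,2\tau]$, apply
Lemma \ref{lm:arctan} to $\Theta=A/(\rho\tau)$. With \eqref{eq:growth},
\[
 \limsup_{\tau\to\infty}\frac1\tau\int_\tau^{2\tau}\|v_j\theta_jR\psi_t\|^2\dd t\le\pi\rho+C/\varrho
\]
for normalized regular solutions, and hence for all normalized solutions. For fixed $\rho$,
these operators $\Theta$ satisfy \eqref{eq:smallop}. Lemma \ref{lm:tight} allows us to remove
$R$, and we let $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periodic}]
Set $M(t)=U(t+t_*,t)$ and define $M_B(t)$ likewise, with $M_\emptyset=1$. Eigenvectors of $M(0)$
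have relatively compact orbits, so they lie in $\cH_*$. The space $\cH_*$ reduces $M(0)$. We show
that the spectrum of the restriction is contained in the countable set
\[
 \Sigma=\bigcup_B\big\{e^{-it_*|F|}\xi\mid\xi\text{ is an eigenvalue of }M_B(0)\big\}.
\]
This implies that the restriction is pure point.

Let $\xi\notin\Sigma$, $|\xi|=1$, and let $\Lambda$ be large. We choose radii
$\varrho_0=\Lambda$ and $\varrho_{k+1}=2\varrho_k'\gg\varrho_k$ recursively, for $0\le k\le N$, and
set
\[
 J_{k,B}=\prod_{i\in B}\chi(|x_i|/\varrho_k)\prod_{j\in F}\theta(|x_j|/\varrho_k'),\qquad
 Q_{k,B}=\one_{|p_B|\le2\Lambda}\prod_{j\in F}\one_{|p_j|\le\iota_k}.
\]
One of the $N+1$ shells between consecutive radii is empty, so $\sum J_{k,B}^2\ge1$.

Given $\varrho_k$, choose a smooth $f_k$ on the unit circle, with values in $[0,1]$ and equal to
$1$ near $\xi$, such that for all $B$ and $t$
\[
 \Big\|\one_{|p_B|\le2\Lambda}\prod_{i\in B}\chi(|x_i|/\varrho_k)\,
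 f_k\big(e^{-it_*|F|}M_B(t)\big)\Big\|\le\Lambda^{-1}.
\]
This is possible because the cutoff is compact, $\xi\notin\Sigma$, and $M_B(t)$ is periodic and
equals $U_{B,t}M_B(0)U_{B,t}^*$.

We then choose $\iota_k$ small and $\varrho_k'$ large. Apply \eqref{eq:decouple} with a cutoff
at scale $\varrho_k'$ which equals $1$ on $\supp J_{k,B}$, and approximate $f_k$ by
trigonometric polynomials. In $J_{k,B}f_k(M(t))$, this replaces $M(t)$ by
$M_B(t)\otimes e^{-it_*H_F^\circ}$ and commutes the factors $\theta$ to the right, with errors
that vanish as $\varrho_k'\to\infty$. On the range of $Q_{k,B}$, Hardy's inequality gives
$H_F^\circ=|F|+O(\iota_k)$. We can thus arrange that
\[
 \|Q_{k,B}J_{k,B}f_k(M(t))\|\le2\Lambda^{-1},\qquad\iota_k^2\varrho_k'\ge\Lambda .
\]

If $\xi$ were in the spectrum of the restriction, there would be a unit vector $\psi\in\cH_*$
with $f_k(M(t))\psi_t=\psi_t$ for all $k$ and $t$. Lemmata \ref{lm:tight} and \ref{lm:far} give
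$\Mean(\|(1-Q_{k,B})J_{k,B}\psi_t\|^2)\le C\Lambda^{-1/2}$. Summing over $k$ and $B$ yields
$1\le C\Lambda^{-1/2}$, with $C$ independent of $\Lambda$. This is false for large $\Lambda$.

The argument applies to every subsystem, which identifies the $\cH_B$. As
$S_B(t+t_*)-S_B(t)\to t_*T_F$ pointwise almost everywhere,
\[
 U_{t_*}\Omega_B=\Omega_B\big(U_{B,t_*}\otimes e^{-it_*T_F}\big).
\]
The spectral statements now follow from Theorem \ref{th:main}. So does the last statement, since
bound states have relatively compact orbits and $S_B(t)$ commutes with $p_F$.
\end{proof}

\section{Growth of the Energy}\label{sec:energy}

This section proves Proposition \ref{prop:energy}, by induction on $N$. The case $N=0$ is
trivial. Errors $O(\cdot)$ are in operator norm. We shift the time dependence of the potential
and set
\[
 U_y=U(t+y,t_0+y),\qquad Y_y=\partial_yU_y,\qquad U=U(t,t_0),\qquad Y=Y_y|_{y=0}.
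\]
Duhamel's formula gives $\|\partial_y^mU_y\|\le C_m\langle t-t_0\rangle^m$. We also have
\begin{equation}\label{eq:Y}
 iY_y=H(t+y)U_y-U_yH(t_0+y),\qquad\text{so}\qquad[H_0,U]=iY+O(1).
\end{equation}
Define
\[
 w(\tau)=1+\sup_{|t-t_0|\le\tau}\|Y\|,\qquad
 \gamma=\limsup_{\tau\to\infty}\frac{\log w(\tau)}{\log\tau}\in[0,1].
\]
We must prove that $\gamma=0$. The first lemma upgrades a norm bound on the work to a bound on
its tails, in the spirit of the John--Nirenberg inequality \cite{JN}. It uses Howland's extended
space \cite{Howland}. Let $\varphi$ be even, with $\hat\varphi\in C_0^\infty(-1,1)$ equal to $1$
on $[-\frac12,\frac12]$ and $\int\varphi=1$. Let $\varphi_\lambda=\lambda\varphi(\lambda\,\cdot)$.

\begin{lemma}\label{lm:JN}
Let $\beta>\gamma$ and $\lambda=\ell^\beta$. Uniformly for $|t-t_0|\le\ell$,
\[
 Y=Y^\flat+O(1),\qquad Y^\flat:=\int\varphi_\lambda(y)\,e^{-iyH_0}Ye^{iyH_0}\,\dd y .
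\]
\end{lemma}

\begin{proof}
On $L^2(\R_y;L^2)$, let $\cN=-i\partial_y$ and let $\cU(t,t_0)$ be the multiplication by $U_y$.
It is a unitary propagator. Set
\[
 \pi(\tau,\lambda)=\sup\big\{\|\one_{\cN\ge a+\lambda}\,\cU(t,t_0)\one_{\cN\le a}\|
 \mid a\in\R,\ |t-t_0|\le\tau\big\}.
\]
Taking adjoints, $\pi$ also bounds the downward transitions. An operator
$X=\one_{\cN\ge a+\lambda}X\one_{\cN\le a}$ equals
$\int_0^\infty e^{-r\cN}[\cN,X]e^{r\cN}\dd r$. Hence
\begin{equation}\label{eq:pi}
 \pi(\tau,\lambda)\le w(\tau)/\lambda,\qquad\pi(\tau,\lambda)\le C_m(\langle\tau\rangle/\lambda)^m .
\end{equation}
Next we show that, for every integer $M\ge1$,
\begin{equation}\label{eq:submult}
 \pi(\tau,\lambda_1+\lambda_2+2\mu)\le M\pi(\tau,\lambda_1)\pi(\tau,\lambda_2)+4M\pi(\tau/M,\mu).
\end{equation}
Let $b=a+\lambda_1+\mu$, $Q=\one_{\cN\ge b}$ and $E=\one_{|\cN-b|\le\mu}$. Divide the time interval
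into $M$ equal parts with endpoints $t_k$. Between the outer projections, $\cU(t,t_0)$ can be
replaced by
\[
 [Q,\cU(t,t_0)]=\sum_k\cU(t,t_{k+1})\,[Q,\cU(t_{k+1},t_k)]\,\cU(t_k,t_0).
\]
Each commutator on the right has norm at most $1$. Placing $E$ on both of its sides changes it by
at most $4\pi(\tau/M,\mu)$. This proves \eqref{eq:submult}.

Let $\beta_*$ be the infimum of the exponents $\beta'$ such that
$\pi(\tau,\tau^{\beta'})=O(\tau^{-\infty})$. By \eqref{eq:pi}, $\beta_*\le1$. Suppose that
$\beta_*>\gamma$. Choose $\delta>0$ and $\beta'<\beta_*$ with $\beta'>\gamma+\delta$ and
$\beta'>(1-\delta)\beta_*$. Take $M=\lceil\tau^\delta\rceil$ and $\mu=\lambda_2=\tau^{\beta'}$.
Then $M\pi(\tau,\mu)\le C\tau^{-c}$ and $\pi(\tau/M,\mu)=O(\tau^{-\infty})$. Iterating
\eqref{eq:submult} gives $\pi(\tau,3k\mu)\le C_k\tau^{-kc}$ for every $k$. So $\beta_*\le\beta'$, a
contradiction. Thus $\beta_*\le\gamma$.

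For $\nu=2^k\lambda$, $k\ge0$, convolve $U_y$ with $\varphi_{2\nu}-\varphi_\nu$. The resulting
multiplication operator is an average of conjugates of $\cU$ by the $e^{ir\cN}$. It changes $\cN$
by an amount of modulus between $\nu/2$ and $2\nu$. In spectral blocks of $\cN$ of length $\nu/8$,
it has a bounded number of nonzero diagonals, with entries of norm at most $C\pi(\ell,\nu/4)$. By
Bernstein's inequality,
\[
 \Big\|Y-\int\varphi_\lambda(y)Y_y\,\dd y\Big\|\le C\sum_\nu\nu\,\pi(\ell,\nu/4)\le C .
\]
We used $\beta>\beta_*$ for $\nu\le\ell^2$, and \eqref{eq:pi} with $m=2$ for $\nu>\ell^2$. Finally,
differentiating \eqref{eq:Y} gives $\partial_yY_y=-i[H_0,Y_y]+O(w(\ell))$. So
$Y_y=e^{-iyH_0}Ye^{iyH_0}+O(|y|w(\ell))$, and $w(\ell)\le C\lambda$.
\end{proof}

Little work is done while one electron is far away, since the potential then acts on a smaller
system.

\begin{lemma}\label{lm:induct}
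Suppose that $\gamma=0$ for fewer than $N$ electrons. For $\delta>0$, $D=\ell^{1+\delta}$ and
$|t-t_0|\le\ell$,
\[
 \|Y\one_{|x|\ge D}\|+\|\one_{|x|\ge D}Y\|\le C_\delta\ell^\delta .
\]
\end{lemma}

\begin{proof}
By taking adjoints, it suffices to bound
$e(D)=\sup_{|t-t_0|\le\ell}\|Y\one_{|x|\ge D}\|$. For $D\ge\ell$, take cutoffs $J_S$ in $S^0_D$,
indexed by the proper subsets $S$, with $\sum J_S=1$ on $|x|\ge D$ and supported in $|x|\ge D/2$.
We require that on $\supp J_S$ the electrons outside $S$ be at distance at least $cD$ from the
origin and from those of $S$.

Use \eqref{eq:decouple} with $H'=H_S(t)+H^\circ_{S^c}$, and denote the corresponding objects by
$U',Y'$. The operator $G=HJ_S-J_SH'$ and its time derivative $\dot G$ are $O(1/D)$, and
$\one_{|x|\le D/4}G=O(D^{-\infty})$. Differentiation with respect to $y$ gives
\[
 YJ_S=J_SY'-i\int_{t_0}^t\big(YGU'+U\dot GU'+UGY'\big)\dd r ,
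\]
where the left factors go from $r$ to $t$ and the right ones from $t_0$ to $r$. By assumption
$Y'=O(\ell^\delta)$. Hence $e(D)\le C\ell^\delta+C(\ell/D)\,e(D/4)$. Start from
$D=\ell^{1+\delta}$, iterate more than $1/\delta$ times, and use $e\le C\ell$.
\end{proof}

On the other hand, the electrons cannot all stay close to the nucleus at high energy.

\begin{lemma}\label{lm:kato}
Let $D\ge10$, $M\ge2$, $\tau=MD$ and $\lambda\ge M^2$. With $J_D=\chi(|x|/D)$, every solution of
\eqref{eq:main} satisfies
\[
 \int_{t_0}^{t_0+\tau}\|\one_{H_0\ge\lambda}J_D\psi_t\|^2\dd t\le CD\log\tau\,\|\psi_{t_0}\|^2 .
\]
\end{lemma}

\begin{proof}
For $E=2^k\lambda$, let $\Pi_E=\one_{[E,2E)}(H_0)$ and let $\tilde\Pi_E$ be the spectral
projection on $[E/2-M\tau,4E+M\tau]$. Then $\sum_E\tilde\Pi_E\le C\log\tau$. Since
$[H_0,J_DU]=O(\tau)$, the integral formula used for \eqref{eq:pi} gives
\[
 \|\Pi_EJ_DU(1-\tilde\Pi_E)\|\le C\tau/(E+M\tau).
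\]
The squares of these bounds, summed over $E$ and integrated in time, give at most
$C\tau M^{-2}\log\tau$.

The solution with initial value $\tilde\Pi_E\psi_{t_0}$ has squared $H^{1/2}$ norm at most
$C(E+M\tau)\|\tilde\Pi_E\psi_{t_0}\|^2$. The integrated form of Lemma \ref{lm:virial} extends to
$H^{1/2}$ by density, and is invariant under time translations. It bounds the contribution of this
solution by
\[
 CD\Big(1+\frac\tau{DE}+\frac{\tau(E+M\tau)}{D^2E^2}\Big)\|\tilde\Pi_E\psi_{t_0}\|^2
 \le CD\|\tilde\Pi_E\psi_{t_0}\|^2 .
\]
We conclude by summing over $E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Assume the result for fewer electrons, and suppose that $\gamma>0$. For $0<\delta<\gamma/2$ and
large $\ell$, put
\[
 \lambda=\ell^{\gamma+\delta},\qquad D=\ell^{1+\delta},\qquad\tau=\ell^{1+\gamma/2}.
\]
Let $f\in C_0^\infty(\R)$ be real with $f(E)=E$ on $[-3,3]$, and let
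$g(E)=E-\lambda f(E/\lambda)$. Then $g=0$ on $[0,3\lambda]$ and $g(H_0)=H_0+O(\lambda)$. Write
$f'(E)=\int e^{irE}k(r)\dd r$. We have $[g(H_0),U]=\mathcal T([H_0,U])$, where
\[
 \mathcal T(X)=X-\int k(r)\int_0^1e^{i\vartheta rH_0/\lambda}Xe^{i(1-\vartheta)rH_0/\lambda}\,\dd\vartheta\,\dd r .
\]
Let $|t-t_0|\le\ell$. By \eqref{eq:Y} and Lemma \ref{lm:JN}, $[g(H_0),U]=Z+O(1)$ with
$Z=\mathcal T(iY^\flat)=O(\lambda)$.

The operator $Y^\flat$ changes $H_0$ by at most $\lambda$. The map $\mathcal T$ multiplies matrix
elements by the divided difference of $g$, which vanishes on $[0,3\lambda]^2$. Hence $Z=GZG$, with
$G=\one_{H_0\ge\lambda}$. Moreover $Z$ is an integral of operators $e^{iaH_0}Ye^{ibH_0}$ against a
measure of bounded mass and bounded first moments, and $[J_D,e^{ibH_0}]=O(|b|/D)$. Lemma
\ref{lm:induct} gives $Z=J_DZJ_D+O(\ell^\delta)$. Altogether,
\begin{equation}\label{eq:window}
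 [g(H_0),U]=J_DG\,Z\,GJ_D+O(\ell^\delta),\qquad\|Z\|\le C\lambda .
\end{equation}

Let $\phi_t,\psi_t$ be normalized solutions in $\cD(H_0)$. Divide an interval of length at most
$\tau$ by a grid $t_k=r+k\ell$. By \eqref{eq:window}, the change of
$\langle\phi_t,H_0\psi_t\rangle$ between its endpoints is at most
\[
 C\lambda+C\frac\tau\ell\,\ell^\delta
 +C\lambda\sum_k\big(\|GJ_D\phi_{t_k}\|^2+\|GJ_D\psi_{t_k}\|^2\big).
\]
Average over $r\in[0,\ell)$. Since $(\tau/D)^2\le\lambda$, Lemma \ref{lm:kato} applies and gives
\[
 w(\ell^{1+\gamma/2})\le C\ell^{\gamma/2+\delta}+C\lambda\frac D\ell\log\ell\le C\ell^{\gamma+3\delta}.
\]
Thus $\gamma(1+\gamma/2)\le\gamma+3\delta$, which fails for small $\delta$. Hence $\gamma=0$, and
\eqref{eq:Y} concludes the proof.
\end{proof}

\end{document}
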